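\documentclass[11pt]{article}

\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{booktabs,enumitem,parskip}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{observation}[theorem]{Observation}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Omt}{\widetilde{\Omega}}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vis}{vis}
\DeclareMathOperator{\out}{out}

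\title{A Polynomial Separation Between One Work Tape and Two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Sorting is slow on a Turing machine with one work tape and a two-way input tape, because the heads must travel. The known
polynomial bounds on this travel either rely on the long output or allow only comparisons of keys. For decision problems that
two work tapes solve in linear time, the best lower bound has been $\Omega(N\log N)$. We prove a polynomial one. Deciding
whether the permutation that sorts $n$ keys of $O(\log n)$ bits is even takes $\Omega(n^{8/7}/\log n)$ steps, even for
randomized nonuniform machines, and faster machines have exponentially small advantage on random keys. Hence some language
that is recognized in real time with two work tapes needs $N^{8/7-o(1)}$ steps with one. With any fixed number of input heads,
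the same holds with exponent $10/9$. The proof rests on a correlation bound against the product of a matrix of low rank and a
family of local tests.
\end{abstract}

\section{Introduction}
\label{sec:intro}

A machine that sorts must bring its heads to the keys, and this can cost far more than comparing them. Wang~\cite{Wan26}
determined the cost in a model that charges for nothing else. If $n$ keys lie on a line, stay in place, and can only be
compared, then two fully adaptive heads travel $\Theta(n^{3/2})$ to sort them. One motivation for that model is the
\emph{off-line one-tape Turing machine}, which has a two-way read-only input tape and one work tape. This machine is free to
copy keys, to hash them, and to mix them with one another. It still needs $\Omega(N^{3/2}/\sqrt{\log N})$ steps to sort an
input of $N$ bits~\cite{MS86,DMS91}. But the proof follows the information to the place where it must be written, and so it
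does not apply to problems with a short answer.

For such problems much less is known. One work tape simulates several with a quadratic slowdown~\cite{HS65}. This is optimal if
the input is given on the work tape~\cite{Hen65}, or if it can be read only once~\cite{Maa85,LV88}. For a two-way input tape,
Maass, Schnitger, Szemer\'edi, and Tur\'an~\cite{MSS87,MSST93} found a language that takes linear time with two work tapes and
$\Omega(N\log N)$ steps with one. To our knowledge this bound has not been improved, which leaves open whether the second tape
ever saves more than logarithmic factors on a decision problem. We ask: \emph{Does travel cost a polynomial factor even when
the machine may do anything with the keys and has to output only one bit?}

The bit we study is the sign of the sorting permutation. For a list $z=(z_1,\dots,z_n)$ of keys from $[n^3]=\{1,\dots,n^3\}$, let
\[
  \sgn(z)=(-1)^{|\{(i,j)\,:\,i<j,\ z_i>z_j\}|}.
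\]
The keys lie one per cell on a read-only tape with $h$ heads. The machine also has one work tape with one head. Its control and
each of its work cells hold $O(\log n)$ bits. Its transition function is arbitrary and may depend on $n$, so local computation
is free and a step pays only for moving the heads by one cell. Section~\ref{subsec:model} has the details.

With two work tapes, radix sort finds the sign in $O(\log n)$ passes. With one, $O(n^{3/2}\log n)$ steps suffice. Both
algorithms are given in Section~\ref{sec:ub}.

\paragraph{Problem.}
Decide whether a machine with one work tape can compute $\sgn(z)$ in $n^{1+o(1)}$ steps.

\subsection{Our Results}
\label{subsec:results}

We show that it cannot. Throughout the paper,
\[
  \alpha=\tfrac87\quad\text{if }h=1,\qquad\qquad \alpha=\tfrac{10}{9}\quad\text{if }h\ge2 .
\]

\begin{theorem}[Lower Bound for the Sign]
\label{thm:main}
Fix $h\ge1$, and let $n$ be sufficiently large. Consider a randomized machine with one work tape and $h$ input heads.
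\begin{enumerate}[label=\textup{(\alph*)}]
  \item If it always stops within $n^{\alpha}/\log n$ steps, then on a uniformly random $z\in[n^3]^n$ it outputs $\sgn(z)$ with
        probability at most $\tfrac12+2^{-n^{\alpha/2}}$.
  \item If it outputs $\sgn(z)$ with probability at least $2/3$ on every list of distinct keys, then on some such list its
        expected number of steps is $\Omega(n^{\alpha}/\log n)$.
\end{enumerate}
\end{theorem}

For ordinary Turing machines this gives a polynomial separation.

\begin{theorem}[Two Tapes Versus One]
\label{thm:tapes}
Some language is recognized in real time by a deterministic Turing machine with two work tapes, but requires worst-case
expected time $\Omega(N^{\alpha}/\log^{4}N)$ on every deterministic or bounded-error randomized Turing machine with one work
tape and $h$ two-way input heads.
\end{theorem}

The same exponents hold for counting the pairs of equal keys in a list, and for satisfiability on randomized machines
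(Corollaries~\ref{cor:sat} and~\ref{cor:equal}). Table~\ref{tab:bounds} places the result among the earlier ones. We do not
determine the exact exponent of the sign. Also, the bound of~\cite{MSST93} holds for nondeterministic machines, and our proof
does not cover them.

\begin{table}[!htb]
\centering
\caption{Time on Turing machines with one two-way input head, for inputs of $N$ bits. A tilde hides polylogarithmic factors.}
\label{tab:bounds}
\medskip
\begin{tabular}{llll}
\toprule
Problem & Output & Two work tapes & One work tape\\
\midrule
Sorting~\cite{MS86,DMS91} & $N$ bits & $\widetilde O(N)$ & $\Omt(N^{3/2})$\\
The language of~\cite{MSST93} & one bit & $O(N)$ & $\Omega(N\log N)$\\
The sign (Theorem~\ref{thm:main}) & one bit & $O(N\log N)$ & $\Omt(N^{8/7})$\\
The padded sign (Theorem~\ref{thm:tapes}) & one bit & real time & $\Omt(N^{8/7})$\\
\bottomrule
\end{tabular}
\end{table}

\subsection{Overview}
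\label{subsec:overview}

Let $h=1$, let the machine run for $T=kn$ steps, and ignore logarithmic factors.

\paragraph{Cutting the Tape.}
We cut the work tape into \emph{regions} of about $s$ cells, at places that the head crosses about $T/s$ times in all. A record
of the crossings, the \emph{skeleton}, has about $T/s$ bits. An input has a given skeleton exactly when it passes one test for
each region. We show that the sign has correlation $2^{-\Omega(s)}$ with every such product of tests. For $s$ slightly above
$\sqrt T$, this pays for the sum over the skeletons.

Let $x$ be the first quarter of the input, and let $y_1,\dots,y_m$ be groups of $s$ consecutive keys in the last quarter. A
typical group is read from $O(k)$ regions. Call a region \emph{light} if only a small multiple of $n/k$ keys of $x$ are read
from it. Then the light regions that read $y_j$ together miss half of $x$. Only $O(k^2)$ regions are \emph{heavy}. The input
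head goes back and forth between $x$ and $y$ only $O(k)$ times, so the heavy regions carry about $k^3s$ bits between the two.
Hence the product of their tests is a matrix $G(x,y)$ whose rank has logarithm about $k^3s$.

Either kind of region is easy to handle alone. The difficulty is to handle both. We could make the light regions harmless by
fixing all keys except $y_j$ and the half of $x$ that they miss. But then only $s$ keys remain on one side, and the heavy regions
can carry all of them. So we have to keep many groups free at once.

\paragraph{Counting Dimensions.}
Let $F(x,y)$ be the sign times the tests of the light regions, and view $F(\cdot,y)$ as a vector $f_y$ indexed by $x$. The
columns of $G$ span a space of dimension $\rank G$. We show that $f_y$ is nearly orthogonal to this space for almost all $y$.

On the half of $x$ that is missed, $f_y$ depends on $y_j$ through the signs of the inversions between that half and $y_j$. The
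other groups multiply these signs by a mask that we do not control. But $y$ is much shorter than $x$, so the masks span a space
of small dimension, and the signs move every such space in many different directions. This gives, for each value $t$ of $y_j$,
a subspace with two properties. It nearly contains $f_y$ when $y_j=t$, and every fixed vector is nearly orthogonal to it for a
random $t$ (Lemma~\ref{lem:test}).

Now project $f_y$ onto the subspaces for $y_1,\dots,y_m$, one after another. By the first property, $f_y$ hardly changes. By the
second property and the independence of the groups, these projections shrink every fixed direction by a factor
$2^{-\Omega(ms)}$. So a space that captures a noticeable part of the vectors $f_y$ has dimension $2^{\Omega(ms)}$
(Theorem~\ref{thm:corr}). We need $ms$ to be larger than $k^3s$ and smaller than $n$. With $s=\sqrt{kn}$, this is possible up
to $k=n^{1/7}$.

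Section~\ref{sec:prelims} fixes the model and the parameters. Section~\ref{sec:corr} contains the linear algebra and does not
mention machines. Section~\ref{sec:lb} proves Theorem~\ref{thm:main} for one input head, and Section~\ref{sec:heads} for
several. Section~\ref{sec:ub} gives the algorithms and the consequences, and Section~\ref{sec:discussion} lists what remains
open.

\subsection{Related Work}
\label{subsec:related}

The closest result is the separation of~\cite{MSS87,MSST93}. For functions with a long output, the polynomial bounds
of~\cite{MS86,DMS91} were extended to machines with a separate output tape, where matrix transposition takes $\Theta(N^{5/4})$
steps~\cite{DM93}. Petersen~\cite{Pet08} gave algorithms for element distinctness and sorting on off-line one-tape machines.
The model of~\cite{Wan26} is incomparable with ours. It has unlimited free memory but allows only comparisons, whereas we allow
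every operation on keys and keep the memory on a tape.

Polynomial lower bounds for decision problems on this machine are known from diagonalization. A one-tape computation can be
sped up by alternation~\cite{MS87}. This gives bounds of the form $N^{1+\Omega(1)}$ for satisfiability on deterministic
machines~\cite{vMR05,Wil06}, with exponents larger than ours. Viola~\cite{Vio22} proved such a bound for randomized machines,
for a function computable in linear time with two quantifier alternations. A deterministic one-tape computation of $T$ steps can
also be simulated in space $\widetilde O(T^{2/5})$~\cite{OAI26}. Arguments of this type apply to problems that are hard for
nondeterministic time, alternating time, or space. They are not known to apply to a problem in deterministic quasilinear time.

Several of our tools are borrowed. Skeletons are a form of crossing sequences~\cite{Hen65}, and cutting the tape at rarely
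visited cells is standard~\cite{MS87,vMR05}. The division into heavy and light regions resembles the sum of a low-rank and a
sparse matrix in matrix rigidity~\cite{Val77}. Choosing two parts of the input that are never read at the same time is the usual
way to handle several input heads~\cite{DG84,BNS92}. Section~\ref{sec:corr} adapts three ideas from quantum information. Signs
of small bias contract the off-diagonal part of a matrix~\cite{AS04}. Measurements that almost surely succeed can be made one
after another~\cite{ANTV02}. The dimension of a space limits the probability of decoding from it~\cite{Nay99}. What we add is
Theorem~\ref{thm:corr}, which combines them in the presence of arbitrary masks, and its use for tapes.

\section{Preliminaries}
\label{sec:prelims}

This section defines the machines and chooses the parameters of the proof.

\subsection{The Model}
\label{subsec:model}

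\begin{definition}[Machines]
\label{def:model}
Fix constants $h\ge1$ and $c\ge1$. A \emph{deterministic machine} for lists of length $n$ consists of the following.
\begin{enumerate}[label=\arabic*.]
  \item \emph{Input tape.} Position $i\in[n]$ holds the key $z_i\in[n^3]$. There are $h$ read-only heads, which start at position
        $1$ and stay in $[n]$.
  \item \emph{Work tape.} The cells are indexed by $\mathbb Z$ and are initially blank. The alphabet has at most $n^c$ symbols.
        There is one head, which starts at cell $0$.
  \item \emph{Control.} There are at most $n^c$ states. They include an initial state and two halting states, with outputs $+1$
        and $-1$. The \emph{status} consists of the number of steps made so far, the state, and the positions of all heads.
  \item \emph{Steps.} A step is an arbitrary function of the status, the keys under the input heads, and the symbol under the
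        work head. It rewrites that symbol, changes the state, and moves each head by at most one. The step is
        \emph{executed at} the work cell that it rewrites.
\end{enumerate}
A \emph{randomized machine} is a probability distribution over deterministic machines with the same $h$ and $c$.
\end{definition}

A step may depend on its number, so a machine that tosses fresh coins in every step is a randomized machine in this sense.

\begin{observation}
\label{obs:sim}
Encode $z$ as a string $u_1(z_1)\cdots u_n(z_n)$ of length at most $n^2$, where each $u_i(z_i)$ has a positive length that does
not depend on $z_i$. A Turing machine with one work tape and $h$ input heads that runs on this string is simulated step for step
by a machine of Definition~\ref{def:model}, for a suitable $c$.
\end{observation}

\begin{proof}
The control stores the position of every input head in the string, and the simulating head stays on $z_i$ while this position
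lies in $u_i(z_i)$. End markers count as parts of $u_1$ and $u_n$.
\end{proof}

\paragraph{Notation.}
Hidden constants may depend on $h$ and $c$, and $n$ is sufficiently large. Logarithms are binary. Expectations over a finite set
are uniform. For real matrices, $\|\cdot\|$ is the operator norm and $\|\cdot\|_F$ is the Frobenius norm, and $M\preceq M'$ means
that $M'-M$ is positive semidefinite. All projections are orthogonal. For $y=(y_1,\dots,y_m)$, we write $y_{-j}$ for $y$ without
its $j$-th entry. Let $\varphi(a,b)=-1$ if $a>b$, and $\varphi(a,b)=1$ otherwise, so that
\begin{equation}
\label{eq:product}
  \sgn(z)=\prod_{i<i'}\varphi(z_i,z_{i'}).
\end{equation}

\subsection{The Parameters}
\label{subsec:params}

The proof uses
\[
  T=\lfloor n^{\alpha}/\log n\rfloor,\qquad k=T/n,\qquad s=\bigl\lceil n^{\alpha/2}\sqrt{\log n}\,\bigr\rceil .
\]
Thus $k\ge1$, $s=o(n)$, and
\begin{equation}
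\label{eq:few}
  (T/s)\log n=O(s/\log n).
\end{equation}
The exponent $8/7$ solves $3(\alpha-1)+\alpha/2=1$, and $10/9$ solves $4(\alpha-1)+\alpha/2=1$. Hence
\begin{equation}
\label{eq:room}
  k^3s\log^2n=O\bigl(n/\log^{1/2}n\bigr)\ \text{ if }h=1,\qquad
  k^4s\log^2n=O\bigl(n/\log^{3/2}n\bigr)\ \text{ if }h\ge2 .
\end{equation}

\section{Correlation with Matrices of Low Rank}
\label{sec:corr}

This section proves the correlation bound on which the paper rests. The only property of the sign that it needs is the following.

\begin{definition}[Mixing]
\label{def:mixing}
Let $X$ and $Y$ be finite sets. The \emph{kernel} of a function $U\colon X\times Y\to\{-1,1\}$ is
$\kappa(x,\tilde x)=\E_{t\in Y}[U(x,t)\,U(\tilde x,t)]$. The function is \emph{$(\lambda,\xi)$-mixing} if
$|\kappa(x,\tilde x)|>\lambda$ for at most $\xi|X|^2$ ordered pairs $(x,\tilde x)$.
\end{definition}

\begin{theorem}[Correlation Bound]
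\label{thm:corr}
Let $0<\lambda\le1$, let $|Y|^m\xi\le\lambda^4$, and let $L=1+m\log|Y|$. Let $F\colon X\times Y^m\to[-1,1]$. Suppose that for
every $j\in[m]$ the set $X$ can be identified with a product $X_j'\times X_j''$ so that, for $x=(x',x'')$,
\begin{equation}
\label{eq:factor}
  F(x,y)=U_j(x',y_j)\,A_j(x,y_{-j})\,B_j(x'',y),
\end{equation}
where $U_j$ is $(\lambda,\xi)$-mixing and $A_j$ and $B_j$ take values in $[-1,1]$. Then every matrix
$G\colon X\times Y^m\to[-1,1]$ satisfies
\[
  \bigl|\E_{x,y}[F(x,y)\,G(x,y)]\bigr|\ \le\ 3mL\lambda^{1/4}+\sqrt{\rank G}\;\bigl(L\sqrt\lambda\,\bigr)^{m/2}.
\]
\end{theorem}

The decomposition of $X$ may be different for each $j$, and nothing is assumed about the complexity of $A_j$ and $B_j$. We first
check that inversions are mixing, and then prove the theorem.

\subsection{Inversions Are Mixing}

\begin{lemma}
\label{lem:mixing}
Let $R=n^3$ and $1\le\nu\le n$. The function $U(x,t)=\prod_{i\le\nu}\prod_{i'\le s}\varphi(x_i,t_{i'})$ on
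$[R]^{\nu}\times[R]^s$ is $(2^{-s},2e^{-\nu/16})$-mixing.
\end{lemma}

\begin{proof}
Let $a_1,\dots,a_{2\nu}$ be the entries of $x$ and $\tilde x$. The entries of $t$ are independent, so
\[
  \kappa(x,\tilde x)=\mu^s,\qquad\text{where}\quad \mu=\E_{b\in[R]}\prod_{i\le2\nu}\varphi(a_i,b).
\]
We bound the probability that $|\mu|>1/2$ for independent uniform $a_i$. Write $a_i=\lceil R\theta_i\rceil$ with independent
uniform $\theta_i\in(0,1)$, and let $\psi(\tau)=(-1)^{|\{i:\theta_i>\tau\}|}$. Then $\mu=\E_b[\psi(b/R)]$. The function $\psi$
is constant on all but at most $2\nu$ of the intervals $((b-1)/R,b/R]$, so $\mu$ differs from $\int_0^1\psi$ by at most
$4\nu/R\le1/4$.

The points $\theta_i$ cut $(0,1)$ into $2\nu+1$ gaps. The function $\psi$ is $-1$ on the second, the fourth, and so on, which
makes $\nu$ gaps. The lengths of the gaps are exchangeable. So these $\nu$ gaps have the same total length, in distribution, as
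the first $\nu$ gaps. Hence $\int_0^1\psi$ is distributed as $1-2\theta_{(\nu)}$, where $\theta_{(\nu)}$ is the $\nu$-th smallest
point. If $|1-2\theta_{(\nu)}|>1/4$, then at least $\nu$ of the $2\nu$ points lie below $3/8$, or at least $\nu$ lie above $5/8$.
By Hoeffding's inequality, each of these events has probability at most $\exp(-2\cdot2\nu/64)=e^{-\nu/16}$.
\end{proof}

\subsection{One Coordinate}

In the next lemma the vectors $a_v$ are the masks. The lemma finds subspaces that contain almost all of a masked copy of
$U(\cdot,t)$, but on average very little of any fixed vector.

\begin{lemma}
\label{lem:test}
Let $U\colon X\times Y\to\{-1,1\}$ be $(\lambda,\xi)$-mixing, where $0<\lambda\le1$, and let $D_t$ be the diagonal matrix with
entries $U(x,t)$, $x\in X$. Let $a_1,\dots,a_r\in\R^X$ have entries of absolute value at most $|X|^{-1/2}$. Suppose that
$r\xi\le\lambda^4$ and $L\ge1+\log r$. Then there are projections $\Pi_t$ on $\R^X$, for $t\in Y$, such that
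\begin{enumerate}[label=\textup{(\alph*)}]
  \item $\E_t[\Pi_t]\preceq L\sqrt\lambda\;\Id$;
  \item $\E_{t,v}\|(\Id-\Pi_t)D_ta_v\|^2\le9L^2\sqrt\lambda$, where $t\in Y$ and $v\in[r]$ are independent.
\end{enumerate}
\end{lemma}

\begin{proof}
We split the span of the masks into at most $L$ levels, show that a random $D_t$ spreads each level out, and assemble the
projections from the levels.

\emph{Levels.} The matrix $\sigma=\E_v[a_va_v^{\top}]$ is positive semidefinite and has rank at most $r$. Its diagonal entries
are at most $1/|X|$, so its trace is at most $1$ and its $i$-th largest eigenvalue is at most $1/i$. List orthonormal
eigenvectors for its nonzero eigenvalues, in decreasing order of eigenvalue. For $0\le\ell\le\log r$, let $P_\ell$ project onto
the span of those with index in $[2^\ell,2^{\ell+1})$, and let $\sigma_\ell=P_\ell\,\sigma P_\ell$. Then
\[
  \|P_\ell\|_F\le2^{\ell/2}\le\sqrt r,\qquad \|\sigma_\ell\|_F\le2^{\ell/2}\cdot2^{-\ell}=2^{-\ell/2}.
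\]
Since $0\preceq\sigma_\ell\preceq\sigma$, every entry of $\sigma_\ell$ has absolute value at most $1/|X|$. Every $a_v$ lies in
the range of $\sigma$, so $a_v=\sum_\ell P_\ell a_v$.

\emph{Spreading.} For a symmetric matrix $M$, let $\cN(M)=\E_t[D_tMD_t]$. This map preserves positive semidefiniteness, and it
multiplies the entry $(x,\tilde x)$ by $\kappa(x,\tilde x)$. Hence
\[
  \tr\bigl(\cN(P_\ell)\,\cN(\sigma_\ell)\bigr)
   =\sum_{x,\tilde x}\kappa(x,\tilde x)^2\,P_\ell(x,\tilde x)\,\sigma_\ell(x,\tilde x).
\]
By the Cauchy--Schwarz inequality, the pairs with $|\kappa|\le\lambda$ contribute at most
$\lambda^2\|P_\ell\|_F\|\sigma_\ell\|_F\le\lambda^2$. There are at most $\xi|X|^2$ other pairs. On them $|\kappa|\le1$, and the
squared entries of $\sigma_\ell$ sum to at most $\xi$. So they contribute at most
$\|P_\ell\|_F\sqrt\xi\le\sqrt{r\xi}\le\lambda^2$, and the trace is at most $2\lambda^2$.

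Let $Q_\ell$ project onto the span of the eigenvectors of $\cN(P_\ell)$ with eigenvalue at most $\lambda$. Then
\begin{equation}
\label{eq:Q}
  Q_\ell\,\cN(P_\ell)\,Q_\ell\preceq\lambda\,\Id
  \qquad\text{and}\qquad
  \Id-Q_\ell\preceq\cN(P_\ell)/\lambda .
\end{equation}
The second relation and the bound on the trace give
\begin{equation}
\label{eq:loss}
  \E_{t,v}\|(\Id-Q_\ell)D_tP_\ell a_v\|^2=\tr\bigl((\Id-Q_\ell)\,\cN(\sigma_\ell)\bigr)\le2\lambda .
\end{equation}

\emph{Projections.} Let $S_t=\sum_\ell Q_\ell D_tP_\ell$. Distinct levels are orthogonal, so
$S_tS_t^{\top}=\sum_\ell Q_\ell D_tP_\ell D_tQ_\ell$. By the first relation in~\eqref{eq:Q},
$\E_t[S_tS_t^{\top}]\preceq L\lambda\,\Id$. Let $\Pi_t$ project onto the span of the eigenvectors of $S_tS_t^{\top}$ with
eigenvalue greater than $\sqrt\lambda$. Then $\Pi_t\preceq S_tS_t^{\top}/\sqrt\lambda$, which proves~(a).

For~(b), the choice of $\Pi_t$ gives $\|(\Id-\Pi_t)S_t\|\le\lambda^{1/4}$. Moreover $\|a_v\|\le1$ and
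\[
  D_ta_v=S_ta_v+\sum_\ell(\Id-Q_\ell)D_tP_\ell a_v .
\]
Apply $\Id-\Pi_t$ to both sides. The triangle inequality in mean square and~\eqref{eq:loss} give
\[
  \bigl(\E_{t,v}\|(\Id-\Pi_t)D_ta_v\|^2\bigr)^{1/2}\le\lambda^{1/4}+L\sqrt{2\lambda}\le3L\lambda^{1/4}. \qedhere
\]
\end{proof}

\subsection{All Coordinates}

\begin{proof}[Proof of Theorem~\ref{thm:corr}]
Let $f_y=F(\cdot,y)/\sqrt{|X|}$ and $g_y=G(\cdot,y)/\sqrt{|X|}$. These vectors have norm at most $1$, and
$\E[FG]=\E_y\langle g_y,f_y\rangle$.

Fix $j$, and write $\R^X$ as the orthogonal sum of copies of $\R^{X_j'}$, one for each $x''\in X_j''$. By~\eqref{eq:factor}, the
component of $f_y$ at $x''$ is
\[
  |X_j''|^{-1/2}\,B_j(x'',y)\;D_{y_j}\,a^{x''}_{y_{-j}},
  \qquad\text{where}\quad a^{x''}_v(x')=|X_j'|^{-1/2}A_j\bigl((x',x''),v\bigr)
\]
and $D_t$ is the diagonal matrix of $U_j(\cdot,t)$. For each $x''$, apply Lemma~\ref{lem:test} to the $|Y|^{m-1}$ vectors
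$a^{x''}_v$. Let $\Pi^{(j)}_t$ be the direct sum over $x''$ of the resulting projections. It depends on $j$ and $t$, but not on
$y_{-j}$. Within a component, $B_j(x'',y)$ is a scalar of absolute value at most $1$. Therefore
\begin{equation}
\label{eq:two}
  \E_t\bigl[\Pi^{(j)}_t\bigr]\preceq L\sqrt\lambda\;\Id,
  \qquad
  \E_y\bigl\|(\Id-\Pi^{(j)}_{y_j})f_y\bigr\|^2\le9L^2\sqrt\lambda .
\end{equation}

Let $M_y=\Pi^{(1)}_{y_1}\cdots\Pi^{(m)}_{y_m}$. We have
\[
  f_y-M_yf_y=\sum_{j=1}^m\Pi^{(1)}_{y_1}\cdots\Pi^{(j-1)}_{y_{j-1}}\bigl(\Id-\Pi^{(j)}_{y_j}\bigr)f_y .
\]
Projections do not increase norms, so the second bound in~\eqref{eq:two} gives $\E_y\|f_y-M_yf_y\|\le3mL\lambda^{1/4}$.

In the product $M_yM_y^{\top}$, only the middle factor $\Pi^{(m)}_{y_m}$ depends on $y_m$. We average over $y_m$, then over
$y_{m-1}$, and so on, using the first bound in~\eqref{eq:two} each time. This gives
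$\E_y[M_yM_y^{\top}]\preceq(L\sqrt\lambda)^m\,\Id$. Let $P$ project onto the span of all $g_y$, so that $\tr P=\rank G$. Then
$|\langle g_y,M_yf_y\rangle|=|\langle g_y,PM_yf_y\rangle|\le\|PM_y\|_F$, and
\[
  \E_y\|PM_y\|_F^2=\tr\bigl(P\,\E_y[M_yM_y^{\top}]\bigr)\le\rank G\cdot(L\sqrt\lambda)^m .
\]
The theorem follows from $|\langle g_y,f_y\rangle|\le\|f_y-M_yf_y\|+\|PM_y\|_F$.
\end{proof}

\section{The Lower Bound}
\label{sec:lb}

This section brings a computation into the form of Theorem~\ref{thm:corr}. Everything before the final proof holds for every $h$.

Fix a deterministic machine. We let it idle in place once it halts, and we consider exactly $T$ steps. Let $\out(z)$ be its output
if it has halted by then, and $0$ otherwise. Let $\vis(p)$ be the number of these $T$ steps that are executed at the work cell
$p$. We may assume that every work cell counts the steps executed at it on a second track, since this multiplies the size of the
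alphabet only by $T+1$.

\subsection{Skeletons}
\label{subsec:skeletons}

A bound on the advantage needs a partition of the inputs, and a cover would not suffice. So we choose the cuts of the tape by a
rule that the regions themselves can verify.

\begin{definition}[Regions, Phases, and Skeletons]
\label{def:skeleton}
Fix an input. For $i\in\mathbb Z$, the \emph{cut} $p_i$ is the leftmost cell of $\{is+1,\dots,(i+1)s\}$ at which $\vis$ is
smallest. The \emph{regions} are the intervals $\{p_i+1,\dots,p_{i+1}\}$. A \emph{phase} is a maximal sequence of consecutive
steps that are executed in one region and whose numbers $t$ have the same value of $\lceil t/s\rceil$. The \emph{skeleton} of the
input consists of the cuts, the numbers $\vis(p_i)$, and the statuses before and after every phase.

A phase \emph{sees} the input positions within distance $s$ of the positions of the input heads at its start. A region, or any
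collection of phases, sees what its phases see. To see a set of positions means to see at least one of them.
\end{definition}

A region has fewer than $2s$ cells. A phase has at most $s$ steps and sees at most $3hs$ positions. The skeleton determines the
regions, the phases, and what they see. From now on a skeleton is the skeleton of at least one input, and $\mathbf 1_\gamma(z)$
indicates that $z$ has skeleton $\gamma$.

\begin{lemma}
\label{lem:count}
A skeleton has at most $4T/s$ phases, and there are $2^{O(s/\log n)}$ skeletons.
\end{lemma}

\begin{proof}
Each $\vis(p_i)$ is at most the average of $\vis$ over its interval, so $\sum_i\vis(p_i)\le T/s$. If two consecutive steps are
executed in different regions, then one of them is executed at a cut. So the region changes at most $2T/s$ times, and there are
at most $2T/s+\lceil T/s\rceil\le4T/s$ phases. The work head can reach only $O(T/s)$ of the intervals, and in every other
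interval the cut is the leftmost cell. Hence $O((T/s)\log n)$ bits describe a skeleton, and~\eqref{eq:few} applies.
\end{proof}

Fix a skeleton $\gamma$ and one of its regions $\rho$. The \emph{test} of $\rho$ on an arbitrary input $z$ is the following
procedure. Start with blank cells in $\rho$, and go through the phases of $\gamma$ that lie in $\rho$, in order. For each of them,
load the recorded status, keep the current contents of $\rho$, and run the machine on $z$ for the recorded number of steps. Reject
if a step would be executed outside $\rho$, or if the resulting status is not the recorded one. At the end, compare the counter of
every cell $p\in\rho$ with the recorded number $\vis(p_i)$, where $p_i$ is the cut in the interval of $p$. Reject unless the
counter is larger for $p<p_i$, equal for $p=p_i$, and at least as large for $p>p_i$.

Let $C_\rho(z)=0$ if the test rejects, and $C_\rho(z)=1$ otherwise. This value depends only on the keys at the positions that
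$\rho$ sees. The test of a region without phases always accepts, because it reads no key and some input has skeleton $\gamma$.

\begin{lemma}
\label{lem:product}
For every skeleton $\gamma$ and every input $z$, $\mathbf 1_\gamma(z)=\prod_\rho C_\rho(z)$.
\end{lemma}

\begin{proof}
If $z$ has skeleton $\gamma$, then each test repeats the part of the computation that is executed in its region, and it accepts.

Conversely, suppose that all tests accept. We claim that after each phase of $\gamma$, the computation on $z$ has the recorded
status, and every region has the contents that its test has reached at that point. This holds at the start. If it holds before a
phase in $\rho$, then the computation and the test of $\rho$ make the same steps. These steps are executed in $\rho$ and end in
the recorded status, so the claim holds after the phase.

In particular, the final counters in the tests are the true values of $\vis$. The last part of the tests then shows that the cuts
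of $z$ and their numbers of visits are the recorded ones. So $z$ has the regions of $\gamma$, and each of its steps is executed
in the region that $\gamma$ prescribes. Hence it has the phases and the statuses of $\gamma$.
\end{proof}

\subsection{Heavy and Light Regions}
\label{subsec:heavy}

The rows and the columns of our matrices come from two parts of the input between which the machine rarely switches.

\begin{definition}[Windows]
\label{def:windows}
Two disjoint intervals $I,J\subseteq[n]$ of $W$ positions each, with $I$ to the left of $J$, are \emph{$(W,C)$-windows} of a
skeleton if
\begin{enumerate}[label=\textup{(\alph*)}]
  \item each of them is seen by at most $CkW/s$ phases, and
  \item the sequence of phases can be cut into at most $Ck$ \emph{stretches} of consecutive phases, none of which sees both $I$
        and $J$.
\end{enumerate}
\end{definition}

\begin{proposition}
\label{prop:skeleton}
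Fix a constant $C$, and let $W=W(n)$ satisfy $k^3s\log^2n=o(W)$. For sufficiently large $n$, every skeleton $\gamma$ that has
$(W,C)$-windows satisfies $\bigl|\E_z[\sgn(z)\,\mathbf 1_\gamma(z)]\bigr|\le2^{-s/5}$.
\end{proposition}

\begin{proof}
We divide the regions into heavy and light ones, bound the rank of the heavy tests, and factor the light tests as
in~\eqref{eq:factor}. All sets of positions and regions chosen below depend only on $\gamma$.

\emph{Groups.} Take $\lfloor W/s\rfloor\ge W/(2s)$ disjoint \emph{groups} of $s$ consecutive positions in $J$. A phase sees at
most $3h$ groups. By Definition~\ref{def:windows}(a), a group is seen by at most $6hCk$ phases on average. Let $d=12hCk$, and call
a group \emph{quiet} if at most $d$ phases see it. At least $W/(4s)$ groups are quiet.

Call a region \emph{heavy} if it sees more than $W/(2d)$ positions of $I$, and \emph{light} otherwise. Counted with multiplicity,
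the phases see at most $3hs\cdot CkW/s$ positions of $I$. So at most $6hCkd=O(k^2)$ regions are heavy.

\emph{Heavy Regions.} Fix the keys outside $I\cup J$, and view a test $C_\rho$ as a matrix whose rows are indexed by the keys in
$I$ and whose columns are indexed by the keys in $J$. A \emph{history} of $\rho$ prescribes its contents at the end of every
stretch, with final counters that pass the last part of the test. There are $n^{O(ks)}$ histories. The test is deterministic, so
$C_\rho$ is the sum over the histories of a product of indicators, one for each stretch. The indicator says that the phases of
this stretch in $\rho$, started on the contents prescribed before the stretch, do not reject and produce the contents prescribed
after it. By Definition~\ref{def:windows}(b), each indicator depends only on the row or only on the column. Hence
$\rank C_\rho\le n^{O(ks)}$.

Rank is submultiplicative under entrywise products. So the product $G$ of the heavy tests has rank at most $2^K$, for a number
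$K=\Theta(k^3s\log n)$ with $K\ge s$ that does not depend on the fixed keys.

Let $m=\lceil6K/s\rceil$. By the hypothesis on $W$,
\begin{equation}
\label{eq:short}
  ms\log n=O(k^3s\log^2n)=o(W).
\end{equation}
In particular, we can choose $m$ quiet groups $J_1,\dots,J_m$. Fix also the keys in the rest of $J$, which does not increase the
rank of $G$. Let $x$ be the list of keys in $I$, and let $y_j\in Y=[n^3]^s$ be the list of keys in $J_j$. Let $F(x,y)$ be
$\sgn(z)$ times the product of the light tests. By Lemma~\ref{lem:product}, $\sgn(z)\,\mathbf 1_\gamma(z)=F(x,y)\,G(x,y)$. It
suffices to bound $|\E_{x,y}[FG]|$ for every choice of the fixed keys.

\emph{Light Regions.} Fix $j\in[m]$. At most $d$ light regions see $J_j$, and together they see at most $W/2$ positions of $I$.
Choose a set $I_j\subseteq I$ of $\nu=\lceil W/2\rceil$ positions that none of them sees. Let $x'$ be the keys in $I_j$, and let
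$x''$ be the keys in $I\setminus I_j$. We distribute the light tests and the factors of~\eqref{eq:product} as follows.
\begin{itemize}
  \item $U_j$ receives the factors $\varphi(z_i,z_{i'})$ with $i\in I_j$ and $i'\in J_j$.
  \item $A_j$ receives the factors with no position in $J_j$, and the tests of the light regions that do not see $J_j$. It does
        not depend on $y_j$.
  \item $B_j$ receives the remaining factors, and the tests of the light regions that see $J_j$. These factors have a position in
        $J_j$ and none in $I_j$, so $B_j$ does not depend on $x'$.
\end{itemize}
This is the form~\eqref{eq:factor}. By Lemma~\ref{lem:mixing}, $U_j$ is $(\lambda,\xi)$-mixing with $\lambda=2^{-s}$ and
$\xi=2^{-\Omega(W)}$.

\emph{The Correlation.} By~\eqref{eq:short}, $|Y|^m\lambda^{-4}=2^{o(W)}$, so $|Y|^m\xi\le\lambda^4$ and Theorem~\ref{thm:corr}
applies. Again by~\eqref{eq:short}, both $m$ and $L=1+m\log|Y|$ are at most $n$. So $L\sqrt\lambda\le2^{-s/3}$, and
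\[
  |\E[FG]|\ \le\ 3n^2\,2^{-s/4}+2^{K/2-ms/6}\ \le\ 3n^2\,2^{-s/4}+2^{-K/2}\ \le\ 2^{-s/5}. \qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $h=1$]
Let $W=\lfloor n/4\rfloor$, and let $I$ and $J$ be the first and the last $W$ positions. They are $(W,20)$-windows of every
skeleton. Indeed, there are at most $4T/s\le20kW/s$ phases in all. Put two phases in the same stretch if their starting times $t$
have the same value of $\lfloor4t/n\rfloor$. This gives at most $4k+1$ stretches. Two positions seen by one stretch are at most
$n/4+2s<n/2$ apart, so no stretch sees both $I$ and $J$.

By~\eqref{eq:room}, Proposition~\ref{prop:skeleton} applies. The skeleton determines $\out(z)$, so Lemma~\ref{lem:count} gives
\begin{equation}
\label{eq:final}
  \bigl|\E_z[\sgn(z)\out(z)]\bigr|\ \le\ \sum_\gamma\bigl|\E_z[\sgn(z)\,\mathbf 1_\gamma(z)]\bigr|
   \ \le\ 2^{O(s/\log n)-s/5}\ \le\ 2^{-n^{\alpha/2}} .
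\end{equation}
How large $n$ must be depends only on $h$ and $c$. So the same bound holds, by averaging, for a randomized machine. This
proves~(a).

For~(b), let $q$ be the probability that the machine halts within $T$ steps on a uniform input. By~\eqref{eq:final}, it halts
within $T$ steps with the wrong answer with probability at least $q/2-o(1)$. A uniform input has two equal keys with probability at
most $1/n$, so a wrong answer has probability at most $1/3+1/n$. Hence $q\le2/3+o(1)$. On a uniform list of distinct keys, the
machine therefore makes more than $T$ steps with probability at least $1/4$, and on some such list it makes at least $T/4$ steps in
expectation.
\end{proof}

\section{Multiple Input Heads}
\label{sec:heads}

Two input heads can read the first and the last quarter of the input at the same time. But they cannot do this for every pair of
much shorter intervals. So windows still exist, and their width shrinks by a factor of about $k$.

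\begin{lemma}
\label{lem:windows}
Let $h\ge2$, $u=\lceil1000h^2k\rceil$, and $W=\lfloor n/u\rfloor$. Every skeleton has $(W,250h)$-windows.
\end{lemma}

\begin{proof}
Take $u$ disjoint intervals of $W$ positions, the \emph{candidates}. We have $W\ge n/(2u)$, and $s\le W$ by~\eqref{eq:room}. Put
two phases in the same \emph{epoch} if their starting times $t$ have the same value of $\lfloor t/W\rfloor$. There are at most
$T/W+1\le3ku$ epochs. Everything that an epoch sees is within distance $W+s\le2W$ of the position of an input head at its start.
So an epoch sees at most $5h$ candidates. A phase sees at most $3h$ candidates.

On average, a candidate is therefore seen by at most $15hk$ epochs and by at most $12hT/(su)\le24hkW/s$ phases. By Markov's
inequality, at least $u/2$ candidates are seen by at most $60hk$ epochs and by at most $96hkW/s$ phases. These candidates form at
least $u^2/16$ pairs. The number of pairs of candidates that are seen by a common epoch is at most
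$3ku\binom{5h}{2}\le38h^2ku<u^2/16$. So two of these candidates, $I$ and $J$, are seen by no common epoch.

They satisfy Definition~\ref{def:windows}(a). For~(b), make each of the at most $120hk$ epochs that see $I$ or $J$ a stretch, and
make each maximal run of other epochs a stretch. This gives at most $240hk+1\le250hk$ stretches.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main} for $h\ge2$]
In Lemma~\ref{lem:windows} we have $W=\Theta(n/k)$, so $k^3s\log^2n=o(W)$ by~\eqref{eq:room}. Hence
Proposition~\ref{prop:skeleton} applies to every skeleton. This gives~\eqref{eq:final}, and parts~(a) and~(b) follow from it as for
$h=1$.
\end{proof}

\section{Algorithms and Consequences}
\label{sec:ub}

This section gives the two upper bounds for the sign, derives Theorem~\ref{thm:tapes}, and treats two further problems.

\subsection{One Work Tape}

\begin{proposition}
\label{prop:one}
For a suitable constant $c$, a deterministic machine with one input head computes $\sgn(z)$ in $O(n^{3/2}\log n)$ steps.
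\end{proposition}

\begin{proof}
Break ties by position, which does not change the inversions. Divide the keys into \emph{batches} of $\lceil\sqrt n\,\rceil$
consecutive ranks, and process the batches in increasing order. The largest key of the current batch is found by binary search on
its value, with $O(\log n)$ counting passes over the input. One more pass copies the batch to the work tape, in input order. During
this pass the control maintains the number of keys of later batches that it has passed, and it adds this number to a total whenever
it meets a key of the current batch. The inversions inside the batch are then counted in $O(n)$ steps, by holding each key in the
control and sweeping the others. Every inversion is counted once, and each of the $O(\sqrt n)$ batches takes $O(n\log n)$ steps.
\end{proof}

\subsection{Two Work Tapes}

Write each number $z_i-1$ with $\lceil3\log n\rceil$ bits, followed by a separator.

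\begin{proposition}
\label{prop:two}
A deterministic Turing machine with two work tapes computes $\sgn(z)$ in $O(n\log^2n)$ steps when this encoding is given on one
of the work tapes.
\end{proposition}

\begin{proof}
The machine runs radix sort. In one round it scans the list twice. It copies to the other tape first the keys whose last bit is $0$
and then those whose last bit is $1$, and it drops this bit. The sign of this rearrangement is given by the parity of the number of
pairs in which a last bit $1$ precedes a last bit $0$, and the finite control computes it during the first scan. Then the old list
is erased and the tapes exchange their roles. A round takes $O(n\log n)$ steps, and after $\lceil3\log n\rceil$ rounds no bits remain.

The rearrangements compose to the stable sorting permutation. Its inversions are the pairs $i<j$ with $z_i>z_j$. So $\sgn(z)$ is
the product of the signs of the rounds.
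\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tapes}]
Consider the following machine with two work tapes. It copies its input up to the first symbol $\#$ to a work tape. It then makes
one step of the algorithm of Proposition~\ref{prop:two} for every further input symbol. At the end of the input, it accepts if the
algorithm has halted with output $+1$. This machine runs in real time on every input, and we take the language that it accepts.

For every large $N$ there is an $n=\Theta(N/\log^2N)$ such that padding the encoding of $n$ keys with $\#$ to length $N$ leaves
enough time for the algorithm. The padded string lies in the language exactly when $\sgn(z)=1$. We regard the padding as part of
$u_n(z_n)$ in Observation~\ref{obs:sim}. By Theorem~\ref{thm:main}(b), a machine with one work tape needs
$\Omega(n^\alpha/\log n)=\Omega(N^\alpha/\log^{2\alpha+1}N)$ expected steps on one of these strings, and $2\alpha+1<4$.
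\end{proof}

\subsection{Other Problems}

In the next statement a formula is a list of clauses, and a literal is a sign followed by the index of a variable.

\begin{corollary}
\label{cor:sat}
Every bounded-error randomized Turing machine with one work tape and $h$ input heads needs worst-case expected time
$\Omt(N^\alpha)$ to decide the satisfiability of formulas of length $N$.
\end{corollary}

\begin{proof}
A multitape computation of $t$ steps has Boolean circuits of size $O(t\log t)$~\cite{PF79}. So by Proposition~\ref{prop:two} the
sign has circuits of size $O(n\log^3n)$. List unit clauses that fix the bits of $z_1,\dots,z_n$, in this order. Append clauses that
describe the gates of the circuit and require the output $+1$. The appended part does not depend on $z$. The formula has length
$O(n\log^4n)$, and it is satisfiable exactly when $\sgn(z)=1$. Now apply Observation~\ref{obs:sim} and Theorem~\ref{thm:main}(b).
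\end{proof}

Our last problem is the counting version of element distinctness.

\begin{corollary}
\label{cor:equal}
Every bounded-error randomized machine with $h$ input heads needs $\Omega(n^\alpha/\log n)$ expected steps, in the worst case, to
compute the parity of the number of pairs $i<j$ with $z_i=z_j$.
\end{corollary}

\begin{proof}
Redefine $\varphi(a,b)$ to be $-1$ if $a=b$ and $1$ otherwise, so that the product in~\eqref{eq:product} encodes this parity. Draw the
keys independently and uniformly from $[W]$, where $W$ is the width of the windows, which depends only on $n$ and $h$. The proof of
Theorem~\ref{thm:main} carries over once we replace Lemma~\ref{lem:mixing}. As in that lemma, it suffices to show that
\[
  \mu=\E_{b\in[W]}\prod_{i\le2\nu}\varphi(a_i,b),\qquad \nu=\lceil W/2\rceil,
\]
satisfies $|\mu|\le1/2$ except with probability $2^{-\Omega(W)}$ over independent uniform $a_i\in[W]$.

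The mean of $\mu$ is $(1-2/W)^{2\nu}$, which lies in $[0,e^{-2}]$. Changing one $a_i$ changes $\mu$ by at most $4/W$. By the
bounded differences inequality, $\mu$ deviates from its mean by more than $1/3$ with probability at most
$2\exp(-W^2/(144\nu))\le2e^{-W/144}$. Finally, $e^{-2}+1/3<1/2$.
\end{proof}

\section{Discussion}
\label{sec:discussion}

Travel costs a polynomial factor even for one bit of the sorted order, and no encoding of the keys on the work tape avoids it. With
one input head, the exponent of the sign lies between $8/7$ and $3/2$. The exponent for simulating linear time on two work tapes by
one lies between $8/7$ and $2$. We do not expect $8/7$ to be the answer to either question.

Two further limits of the proof remain. Determinism is used to write a test as a sum over histories. For a nondeterministic machine
the sum becomes a disjunction, which can have large rank. The proof also needs a function that has small correlation with
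every bounded matrix of low rank. Element distinctness is not of this kind, because one pair of equal keys certifies a negative
answer. We believe that both limits belong to the method.

\begin{conjecture}
There is an $\varepsilon>0$ such that every nondeterministic Turing machine with one work tape and a two-way input tape needs
$\Omega(n^{1+\varepsilon})$ steps to verify that $n$ keys of $\lceil3\log n\rceil$ bits are distinct.
\end{conjecture}

\end{document}
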